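\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\s}{{\mathbb S}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}
\title{Topological involutions on simply connected $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
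\subjclass[2020]{Primary 57M60, Secondary 57S17, 57K40, 57N60}

\begin{abstract}
We prove that the fake complex projective plane admits a topological involution. This answers a question of Edmonds, Problem 4.124(A) in Kirby's list. More generally, let $X$ be any closed, simply connected topological $4$-manifold. We show that every isometry of order two of its intersection form is induced by an involution of $X$, and that every finite cyclic group acts effectively on $X$ inducing the identity on homology. The actions are smooth away from one fixed point. By a theorem of Kwasik and Vogel, this point cannot be avoided in general. The main technical result closes up a smooth action on a $4$-manifold bounded by a homology sphere, without assuming that the action on the boundary is free. Its proof uses an infinite sequence of ribbon doublings of discs to engulf the boundary in an invariant set, which can then be collapsed to a manifold point.
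\end{abstract}

\maketitle

\section{Introduction}

Closed, oriented, simply connected topological $4$-manifolds are classified by the intersection form and the Kirby--Siebenmann invariant $\ks\in\Z/2$, cf. \cite{F,FQ}. The simplest one without a smooth structure is the fake complex projective plane, or {\it Chern manifold}, denoted by $\Ch$. It is homotopy equivalent to $\C\P^2$ and has $\ks(\Ch)=1$.

The symmetries of these manifolds have been studied since the mid-1980s, mostly under the hypothesis of local linearity (see the survey \cite{E2}). The prime $2$ was soon found to behave differently from the odd primes:

\begin{itemize}
\item For every odd prime $p$, every closed, simply connected $4$-manifold has a homologically trivial action of $\Z/p$ which is locally linear except perhaps at one isolated fixed point (Edmonds \cite{E1}).
\item There is no locally linear involution on $\Ch$ (Kwasik \cite{Kw}). In fact, a closed orientable $4$-manifold with a locally linear involution has $\ks=0$ (Kwasik--Vogel \cite{KV}). For the groups which act locally linearly on $\Ch$, see Wilczy\'nski \cite{W}.
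\item A closed, simply connected spin $4$-manifold of nonzero signature has no homologically trivial, locally linear involution (Matumoto \cite{Mat}, Ruberman \cite{Ru}).
\end{itemize}

Edmonds asked whether $\Ch$ admits any involution at all. The question is Problem 4.124(A) in Kirby's list \cite{Kir}, and it is repeated in \cite{E2}. We show here that the answer is yes, and that all obstructions to orientation-preserving involutions on simply connected $4$-manifolds disappear once a single singular point is allowed. Call an action on a topological $4$-manifold $X$ {\it almost smooth} if it has a fixed point $x_\infty$ such that the action on $X\setminus\{x_\infty\}$ is smooth in some smooth structure.

\begin{theorem}\label{chern}
Every finite cyclic or dihedral group has an effective, almost smooth action on $\Ch$. In particular, $\Ch$ admits topological involutions. There is one which acts by $-1$ on $H_2(\Ch)$ and whose fixed-point set is homeomorphic to $\R\P^2$. There is another which acts trivially on $H_2(\Ch)$ and whose fixed-point set is the disjoint union of a $2$-sphere and a point.
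\end{theorem}

\begin{theorem}\label{main}
Let $X$ be a closed, oriented, simply connected topological $4$-manifold.
\begin{itemize}
\item[(1)] Every isometry $t$ of the intersection form of $X$ with $t^2=1$ is induced by an orientation-preserving, almost smooth involution of $X$.
\item[(2)] For every $n\geq 2$, there is an effective, almost smooth action of $\Z/n$ on $X$ which is trivial on $H_\ast(X)$.
\end{itemize}
\end{theorem}

The usual way to construct such actions is due to Edmonds \cite{E1} and Edmonds--Ewing \cite{EE}. One builds an equivariant $2$-handlebody $N$ with the required intersection form, and then extends the action over the contractible manifold bounded by the homology sphere $\partial N$. The second step is done by surgery in the quotient, and it requires the action on $\partial N$ to be free (compare \cite[\S 11.10]{FQ}). We keep the first step and replace the second. In place of freeness on $\partial N$ we use the following notion.

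\begin{definition}(Disc system)\label{system}
Let a finite group $G$ act smoothly on a compact smooth $4$-manifold $N$ with connected boundary. A {\it disc system} in $N$ is a finite collection $\D$ of pairwise disjoint, smoothly and neatly embedded $2$-discs which are permuted freely by $G$. It is {\it complete} if the circles $\partial D$, $D\in\D$, normally generate $\pi_1(\partial N)$.
\end{definition}

When $\partial N$ is an integral homology sphere, we write $\hat N$ for the closed manifold obtained by gluing to $N$ a compact contractible topological $4$-manifold. The main technical result is the following.

\begin{theorem}\label{closing}
Let a finite group $G$ act smoothly, effectively and preserving orientation on a compact, connected, oriented smooth $4$-manifold $N$. Suppose that $\partial N$ is an integral homology sphere and that $N$ contains a complete disc system. Then there are an almost smooth action of $G$ on $\hat N$ and an equivariant map $f:N\rightarrow\hat N$, homotopic to the inclusion, such that the set $A=f^{-1}(x_\infty)$ has the following properties.
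\begin{itemize}
\item[(1)] $A$ contains $\partial N$, and $G$ acts freely on $A\setminus\partial N$.
\item[(2)] $f$ induces a homeomorphism $N/A\rightarrow\hat N$.
\end{itemize}
\end{theorem}

\noindent{\bf Remarks}
(1) The action on $\hat N$ is effective and preserves orientation, and it induces the given action on $H_2(\hat N)=H_2(N)$. The fixed-point set in $\hat N$ of a nontrivial subgroup is the one-point compactification of its fixed-point set in the interior of $N$.

(2) We do not claim that the subset $N$ of $\hat N$ is invariant under the new action.

(3) The point $x_\infty$ is in general a true singularity. For instance, by \cite{Kw} the involutions in Theorem \ref{chern} are not locally linear there. In contrast to the singular points in \cite{E1}, it lies on a fixed surface.

\vspace{2mm}

The proof of Theorem \ref{closing} borrows two ideas from Casson \cite{Cas}. One is to kill a perfect fundamental group by commutator relations. The other is to replace a disc, over and over, by two oppositely oriented copies joined by a band, as in the description of the complement of a Casson handle. What we add is the choice of the bands. They follow loops which generate $\pi_1(\partial N)$ and yet are null-homotopic in the complement of the discs. Bands can be made equivariant by general position, and the null-homotopies are allowed to cross the fixed-point sets. Freedman's theory enters only at the end, through the cellularity criterion, and it is applied without any group action.

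Two orientation-preserving homeomorphisms of a closed, simply connected $4$-manifold are isotopic if they agree on $H_2$ (Perron \cite{Per}, Quinn \cite{Q}; see also \cite{GGHKP}). Hence Theorem \ref{main}(1) solves the topological Nielsen realization problem for orientation-preserving mapping classes of order two.

\begin{corollary}
Let $\phi$ be an orientation-preserving homeomorphism of a closed, simply connected topological $4$-manifold. If $\phi^2$ is isotopic to the identity, then $\phi$ is isotopic to an involution.
\end{corollary}

This applies to the Dehn twist about a $(-2)$-sphere in a $K3$ surface. Farb and Looijenga \cite{FL} showed that this twist is not topologically isotopic to any diffeomorphism of finite order, and Konno \cite{Ko} extended their result to all smooth spin $4$-manifolds of nonzero signature.

Our method does not decide the following two questions. The second is a special case of a problem of Schultz, cf. \cite[\S 2]{E2}.

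\begin{question}
(1) Does every smooth, orientation-preserving action of a finite group on an integral homology $3$-sphere extend to a topological action on a compact contractible $4$-manifold?

(2) Does $\Ch$ admit a nontrivial topological $\s^1$-action?
\end{question}

Section 2 states the results that we quote and proves three lemmas on lattices. Theorem \ref{closing} is proved in Section 3. In Section 4 we construct actions with complete disc systems from invariant links in $\s^3$, and Section 5 completes the proofs of Theorems \ref{chern} and \ref{main}. Theorem \ref{chern} does not depend on the lattice lemmas, and from Section 4 it needs only Lemma \ref{trace}.

Homology has integer coefficients throughout. A {\it lattice} is a finitely generated free abelian group with an integral symmetric bilinear form $x\cdot y$.

\section{Background and preliminary lemmas}

We use three results from the topology of $4$-manifolds. The first two are in \cite{F} and \cite[Chapters 9 and 10]{FQ}.

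\begin{itemize}
\item[(F1)] Every integral homology $3$-sphere $\Sigma$ bounds a compact contractible topological $4$-manifold. If $N$ is compact, oriented and smooth with $\partial N=\Sigma$, then $\ks(\hat N)$ is the Rochlin invariant of $\Sigma$.
\item[(F2)] If two closed, oriented, simply connected topological $4$-manifolds have the same Kirby--Siebenmann invariant, then every isometry between their intersection forms is induced by an orientation-preserving homeomorphism. For an even form, $\ks$ is determined by the signature.
\item[(F3)] Let $Z$ be a compact subset of a closed topological $4$-manifold $X$. Suppose that for every neighborhood $O$ of $Z$, the inclusion $Z\rightarrow O$ is null-homotopic, and there is a neighborhood $O'\subset O$ of $Z$ such that all loops in $O'\setminus Z$ are null-homotopic in $O\setminus Z$. Then $Z$ is cellular.
\end{itemize}

Statement (F3) is the cellularity criterion in dimension four, see Freedman \cite[Theorem 1.11]{F} and Repov\v{s} \cite{Rep}. For a cellular set $Z$, the quotient map $X\rightarrow X/Z$ is a uniform limit of homeomorphisms (cf. \cite[\S 5]{Dav}). In particular, it is homotopic to a homeomorphism.

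For a framed oriented link $L\subset\s^3$, let $N(L)$ be the result of attaching $2$-handles to $B^4$ along $L$. The components of $L$ give a basis of $H_2(N(L))$, in which the intersection form is the linking matrix. Suppose that this matrix is unimodular, with signature $\sigma$. Then $\partial N(L)$ is a homology sphere, and there is a unique {\it characteristic sublink} $L_c$, determined by $L_c\cdot x\equiv x\cdot x\pmod 2$ for all $x$. By (F1) and the surgery formula for the Rochlin invariant (cf. \cite[Appendix C]{KM}),
\begin{equation}\label{ks}
\ks\bigl(\widehat{N(L)}\bigr)\equiv\frac{\sigma-L_c\cdot L_c}{8}+\Arf(L_c)\pmod 2 .
\end{equation}

Here the Arf invariant is that of Robertello \cite{Rob}. It is defined for {\it proper} oriented links, i.e., those in which every component has even linking number with the union of the others. A {\it fusion} is a band sum of two distinct components, compatible with the orientations. The Arf invariant of a proper link is the Arf invariant of any knot obtained from it by fusions. Thus it is unchanged by fusions and additive under split unions. The trefoil and the Whitehead link have Arf invariant $1$. The $(n,\ell)$ torus knot has Arf invariant $(n^2-1)(\ell^2-1)/24$ modulo $2$.

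We turn to lattices. We shall use several times that $SL_r(\Z)\rightarrow SL_r(\Z/q)$ is onto for every $q$.

\begin{lemma}\label{congruence}
Let $H$ be a unimodular lattice and let $q\geq 1$. If $H$ is odd, it has a basis $\{e_i\}$ with $e_i\cdot e_j\equiv 0\pmod q$ for all $i\neq j$. If $H$ is even, it has a basis with $e_i\cdot e_j\equiv 1\pmod q$ for all $i\neq j$.
\end{lemma}

\begin{proof}
Assume $H\neq 0$, and let $Q$ be a Gram matrix of $H$. If $H$ is odd, let $Q_0$ be a diagonal matrix with entries $\pm1$ of the same rank and signature. If $H$ is even, its rank is an even number $2m$, and $\det Q=(-1)^m$ because the signature is divisible by $8$. In this case let $Q_0$ be the sum of the matrix with all entries $1$ and a diagonal matrix with $m$ entries $1$ and $m$ entries $-1$. Then $Q_0$ is even and $\det Q_0=(-1)^m$.

In both cases $Q$ and $Q_0$ are equivalent over the $p$-adic integers for every prime $p$. Indeed, odd unimodular lattices of a given rank and signature lie in one genus, and the $p$-adic class of an even unimodular lattice depends only on its rank and determinant (cf. \cite[Chapter 15]{CS}). Since $\det Q=\det Q_0$, a $p$-adic equivalence has determinant $\pm1$. The form $Q_0$ has a vector of square $\pm1$ or $2$. Composing with the reflection in this vector if necessary, we make the determinant $1$. The Chinese remainder theorem now gives a matrix in $SL_r(\Z/q)$, where $r$ is the rank, which carries $Q$ to $Q_0$ modulo $q$. Any lift to $SL_r(\Z)$ gives the required basis.
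\end{proof}

\begin{lemma}\label{even}
Let $M$ be an even lattice whose determinant is a power of $2$ up to sign. Suppose that the form on $M/2M$ has rank $2m>0$. Then there are vectors $a_1,\dots,a_m,b_1,\dots,b_m$, forming part of a basis of $M$, such that
$$
a_i\cdot a_j=0\ \ (i\neq j),\qquad a_i\cdot b_j=\delta_{ij},\qquad b_i\cdot b_j\equiv 0\pmod 2 .
$$
\end{lemma}

\begin{proof}
If $M$ has rank $2$, then it is even and unimodular, hence a hyperbolic plane, and the lemma is clear. Assume that the rank is at least $3$. For every prime $p$, the form on $M/pM$ has rank at least $2m$.

We first choose pairwise orthogonal vectors $a_1,\dots,a_m$, with squares $k_i=a_i\cdot a_i$, so that for each $j\leq m$:
\begin{itemize}
\item[(i)] the map $M\rightarrow\Z^j$, $x\mapsto(x\cdot a_1,\dots,x\cdot a_j)$, is onto;
\item[(ii)] the numbers $k_1/2,\dots,k_j/2$ are odd and pairwise coprime.
\end{itemize}
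Suppose $a_1,\dots,a_j$ have been chosen, where $0\leq j<m$, and let $K$ be the kernel of the map in (i). For every $p$, the subspace $K/pK$ of $M/pM$ has codimension $j$, so the form on it has rank at least $2m-2j\geq2$. Hence the first two invariant factors of a Gram matrix of $K$ equal $1$. It follows that there are $e_1,e_2,f_1,f_2\in K$ with $e_\alpha\cdot f_\beta=\delta_{\alpha\beta}$.

Set $q=4|k_1\cdots k_j|$. One of $e_1$, $f_1$, $e_1+f_1$ has square $\equiv2\pmod 4$, and each of these three has odd product with some vector of $K$. For each odd $p$, some vector of $K$ has nonzero square modulo $p$. By the Chinese remainder theorem we find $a_0\in K$ such that $a_0\cdot a_0\equiv 2\pmod 4$, $a_0\cdot a_0$ is prime to the odd prime factors of $q$, and $a_0\cdot K\not\subset p\Z$ for all primes $p\mid q$. Consider
$$
a=a_0+q(\xi e_1+\eta e_2),\qquad a\cdot f_1=a_0\cdot f_1+q\xi,\qquad a\cdot f_2=a_0\cdot f_2+q\eta .
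$$
Choose $\xi\in\Z$ with $a\cdot f_1\neq0$. Then choose $\eta\in\Z$ so that $a\cdot f_2$ is not divisible by any prime which divides $a\cdot f_1$ but not $q$. Now $a\cdot K=\Z$, so $a_{j+1}=a$ satisfies (i) and (ii).

Next we choose the $b_i$. From now on $K$ is the kernel for $j=m$. Its rank $r$ is at least $\max(m,2)$. By (i) there are $b_i^0\in M$ with $a_i\cdot b_j^0=\delta_{ij}$, and then $v_i=a_i-k_ib_i^0$ lies in $K$. We claim that $K$ has a basis $w_1,\dots,w_r$ with
$$
w_i\equiv v_i\pmod{k_iK},\qquad 1\leq i\leq m .
$$
Fix a reference basis of $K$. It suffices to find, for each prime power $p^e>1$ exactly dividing $k_1\cdots k_m$, a basis of $K/p^eK$ of determinant $1$ which satisfies these congruences. By (i) the $a_i$ are independent modulo $p$, and $v_i\equiv a_i\pmod{pM}$ when $p\mid k_i$. So we may take $w_i=v_i$ for those $i$ with $p\mid k_i$, and complete these vectors to a basis. If $p$ is odd, only one vector has been prescribed, and we correct the determinant by multiplying another one by a unit. If $p=2$, the congruences are only modulo $2$, and we may multiply $w_1$ by a unit. This proves the claim.

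Put $b_i=b_i^0+(v_i-w_i)/k_i$. Then $a_i\cdot b_j=\delta_{ij}$ and $w_i=a_i-k_ib_i$. Since $M$ is the direct sum of $K$ and the span of the $b_i$, the vectors $a_i,b_i$ are part of a basis of $M$.

Finally, replace each $b_j$ by $b_j+\sum_{i<j}(b_i\cdot b_j)w_i$. This changes neither the span of the $a_i,b_i$ nor the products $a_i\cdot b_j$. Modulo $2$ we have $w_i\cdot b_j\equiv\delta_{ij}$ and $w_i\cdot w_j\equiv0$. Therefore the new products $b_i\cdot b_j$ are even for $i\neq j$. They are even for $i=j$ because $M$ is even.
\end{proof}

Let $t$ be an isometry of a lattice $H$ with $t^2=1$. By the classification of integral representations of $\Z/2$ (cf. \cite{Rei}), $H$ has a basis of the form
$$
\{p_i\}\cup\{s_j\}\cup\{y_k,ty_k\},\qquad tp_i=p_i,\quad ts_j=-s_j .
$$
The number of vectors $p_i$ does not depend on the basis, since it is the dimension of $\ker(1-t)/(1+t)H$ over $\F_2$. We call such a basis {\it adapted} if $p_i\cdot p_{i'}$ is even for $i\neq i'$, and each $s_j$ has odd product with at most one $s_{j'}$, $j'\neq j$. The second condition can always be arranged by a change of basis in the span of the $s_j$, because a symmetric bilinear form over $\F_2$ is an orthogonal sum of forms of dimension at most $2$. The next lemma deals with the first condition.

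\begin{lemma}\label{normal}
Let $t$ be an isometry of a unimodular lattice $H$ with $t^2=1$. Then for some $m\geq0$ there is a basis $\mathcal B\sqcup\{a_1,\dots,a_m\}$ of $H$ with the following properties.
\begin{itemize}
\item[(a)] $\mathcal B$ is an adapted basis of a $t$-invariant sublattice, and it contains distinct $t$-fixed vectors $b_1,\dots,b_m$ of even square.
\item[(b)] $ta_i=a_i$, $a_i\cdot b_i=1$, and $a_i$ is orthogonal to all basis vectors other than $a_i$ and $b_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with a basis $\{p_i,s_j,y_k,ty_k\}$ as above. Suppose first that there are no $p_i$, or that some $p_i$ has odd square. A non-alternating symmetric form over $\F_2$ is diagonalizable, so $H$ has an adapted basis, and we take $m=0$.

Now suppose that there are some $p_i$, and that all have even square. The sublattice $M=\ker(1-t)$ has the basis $\{p_i,\,y_k+ty_k\}$. It is an even lattice and a direct summand of the abelian group $H$. After inverting $2$ it is an orthogonal summand of $H$, so $\det M$ is a power of $2$ up to sign.

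The vectors of $(1+t)H$ have even product with all of $M$. Conversely, let $x\in M$ have even product with all of $M$. By unimodularity there is $y\in H$ with $2y\cdot z=x\cdot z$ for all $z\in M$. Then $(1+t)y-x$ lies in $M$ and is orthogonal to $M$, so $x=(1+t)y$. Thus the rank of the form on $M/2M$ equals the number of vectors $p_i$. This form is alternating, so the number is even, say $2m$.

Take $a_i,b_i$ from Lemma \ref{even}, and let $P$ be their span. It is a direct summand of the abelian group $H$, so the form gives a surjection $H\rightarrow P^\ast=\operatorname{Hom}(P,\Z)$. The image of $(1+t)H$ is $2P^\ast$. The image of $P$ has odd index, as $\det P$ is odd. Hence $M\rightarrow P^\ast$ is onto. Products with vectors of $M$ are $t$-invariant functionals on $H$, so there is an equivariant retraction $H\rightarrow P$. Its kernel $R$ is a $t$-invariant complement of $P$.

Replace $R$ by its image under the equivariant map $x\mapsto x-\sum_i(x\cdot a_i)b_i$. It is still an invariant complement of $P$, and it is now orthogonal to all $a_i$. Since $P$ accounts for all $2m$ fixed basis vectors of $H$, the lattice $R$ has an adapted basis with no vectors of type $p_i$. Let $\mathcal B$ consist of this basis together with $b_1,\dots,b_m$.
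\end{proof}

\section{Disc systems and the fundamental group}

In this section $G$ and $N$ are as in Theorem \ref{closing}, and $\Sigma=\partial N$. Fix an equivariant collar $\Sigma\times[0,1]\subset N$ with $\Sigma=\Sigma\times\{0\}$. The action on $\Sigma$ is effective and preserves orientation, so the points of $\Sigma$ with nontrivial isotropy form a finite graph, possibly empty. Interiors and frontiers are taken in the topology of $N$.

Let $\D$ be a complete disc system, and write $|\D|$ for the union of its discs. The group acts freely on $|\D|$. After an equivariant isotopy the discs are vertical near $\Sigma$. A {\it thickening} of $\D$ is an invariant set
$$
W=\Sigma\times[0,\epsilon]\ \cup\ \bigcup_{D\in\D}D\times B^2 .
$$
Here the $D\times B^2$ are disjoint closed tubular neighborhoods, permuted by $G$ together with their product structures, and each disc $D\times\{z\}$ meets $\Sigma\times[0,2\epsilon]$ in the vertical annulus over its boundary. Every neighborhood of $\Sigma\cup|\D|$ contains a thickening. The frontier $\partial_+W$ of $W$ is obtained from $\Sigma$ by surgery, so it is a closed connected $3$-manifold. By a {\it meridian} of $\D$ we mean a circle $\{d\}\times\partial B^2$ lying in $\partial_+W$, where $d\in D\in\D$. Viewing the cobordism $W$ from its two ends, we have:

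\begin{itemize}
\item[(W1)] $W$ deformation retracts to $\Sigma\cup|\D|$. In particular, $W$ is simply connected, because $\D$ is complete.
\item[(W2)] $W$ is obtained from a collar of $\partial_+W$ by attaching $2$-handles along meridians of $\D$.
\end{itemize}

The following lemma is the key step.

\begin{lemma}\label{double}
Let $W$ be a thickening of a complete disc system $\D$. Then there is a complete disc system $\D'$, contained in $\Int W$, such that
\begin{itemize}
\item[(1)] every disc of $\D'$ represents $0$ in $H_2(W,\Sigma)$;
\item[(2)] every meridian of $\D$ is null-homotopic in $W\setminus(\Sigma\cup|\D'|)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E$ be the closure of $\Sigma\setminus\bigcup_D(\partial D\times B^2)$, and fix $z_0\in\partial B^2$. Let $\Gamma\subset\pi_1(E)$ be the normal subgroup generated by the longitudes $\partial D\times\{z_0\}$, $D\in\D$. The map $\pi_1(E)\rightarrow\pi_1(\Sigma)$ is onto, and the images of the longitudes normally generate $\pi_1(\Sigma)$. Therefore {\it $\Gamma$ maps onto $\pi_1(\Sigma)$}.

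Choose one disc $D$ from each orbit in $\D$, orient it, and make the following choices for it. Fix $d\in\partial D$, and use $(d,z_0)$ as the base point. Let $u_1,\dots,u_r$ be based loops in $E$ which represent elements of $\Gamma$ and generate $\pi_1(\Sigma)$. In the disc $\{d\}\times B^2$, choose $2r$ interior points $z_i^\pm$, and arcs $\alpha_i^\pm$ from $z_0$ to $z_i^\pm$ which are disjoint except at $z_0$. Let $\mu_i^\pm$ be the loop which follows $\alpha_i^\pm$, circles $z_i^\pm$ counterclockwise, and returns. We order the arcs so that, in the punctured disc,
\begin{equation}\label{product}
[\{d\}\times\partial B^2]=\mu_1^+\mu_1^-\,\mu_2^+\mu_2^-\cdots\mu_r^+\mu_r^- .
\end{equation}
Let $D_i^\pm=D\times\{z_i^\pm\}$, where $D_i^+$ has the orientation of $D$ and $D_i^-$ has the opposite one. The path
$$
\beta_i=(\alpha_i^+)^{-1}\,u_i\,\alpha_i^-
$$
runs in $\Sigma$ from $\partial D_i^+$ to $\partial D_i^-$.

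Let $\Lambda\subset\Sigma$ be the link formed by all the circles $\partial D_i^\pm$ and their translates. The interior of each $\beta_i$ misses $\Lambda$. We perturb the paths $\beta_i$, keeping them fixed near their ends and keeping their interiors off $\Lambda$. Since $\dim\Sigma=3$, we can make them miss the graph of points with nontrivial isotropy. By general position in the quotient of the free part of $\Sigma$, we can also make all these paths and their translates embedded and pairwise disjoint. Thicken $\beta_i$ to a narrow band joining $\partial D_i^+$ to $\partial D_i^-$, compatibly with their orientations, and translate these bands by $G$. Let $\Lambda'$ be the link obtained from $\Lambda$ by the band sums.

Define an invariant surface in $\Int W$ as follows. Outside $\Sigma\times[0,\epsilon/2]$ it agrees with the union of the discs $D_i^\pm$ and their translates. At the level $\epsilon/2$ it is the union of $\Lambda$ and the bands. Below this level it is $\Lambda'\times[0,\epsilon/2)$. After rounding corners equivariantly, its components form a disc system $\D'$. This consists of the band sums $D_i'$ of $D_i^+$ and $D_i^-$, and of their translates. In $H_2(W,\Sigma)$ we have $[D_i']=[D]-[D]=0$, which gives (1).

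We check that $\D'$ is complete. Let $c\in\pi_1(\Sigma)$ be the class of $\partial D\times\{z_0\}$. The circle $\partial D_i'$ is freely homotopic in $\Sigma$ to $c\,u_i\,c^{-1}u_i^{-1}$. Let $\Pi$ be the quotient of $\pi_1(\Sigma)$ by the normal subgroup generated by the boundaries of the discs of $\D'$. As the $u_i$ generate $\pi_1(\Sigma)$, the class $c$ is central in $\Pi$. By symmetry, the boundary of every disc of $\D$ represents a central element of $\Pi$. These elements normally generate $\Pi$, so $\Pi$ is abelian. Since $H_1(\Sigma)=0$, it is trivial.

It remains to prove (2). Put $W^\circ=W\setminus(\Sigma\cup|\D'|)$. We regard $E$, the paths $\beta_i$, and the loops $u_i$, $\mu_i^\pm$ as lying at the level $3\epsilon/4$, above the bands. There each longitude bounds a subdisc of the corresponding disc $D\times\{z_0\}$, and this subdisc lies in $W^\circ$. Hence $\Gamma$ maps trivially to $\pi_1(W^\circ)$, and in particular
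$$
u_i=1\quad\mbox{in }\pi_1(W^\circ).
$$
On the other hand, $\mu_i^+$ and $(\mu_i^-)^{-1}$ are positively oriented normal circles of the oriented disc $D_i'$. Slide a normal circle down $D_i^+$, along the core of the band, and up $D_i^-$. The point of the circle which lies above the band traces out a copy of $\beta_i$. This gives the usual band relation
$$
\mu_i^+=u_i\,(\mu_i^-)^{-1}u_i^{-1}\quad\mbox{in }\pi_1(W^\circ).
$$
Consequently $\mu_i^+\mu_i^-=1$ for all $i$. By \eqref{product}, the circle $\{d\}\times\partial B^2$ at the level $3\epsilon/4$ is null-homotopic in $W^\circ$. It is homotopic to the meridians of $D$ within the part of $D\times\partial B^2$ above the bands. So (2) holds for $D$, and by symmetry it holds for the translates of $D$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{closing}}

\vspace{3mm}

Start with a complete disc system $\D_1$ and a thickening $W_1$. Given $\D_k$ and $W_k$, let $\D_{k+1}$ be the system provided by Lemma \ref{double}. The null-homotopies in Lemma \ref{double}(2) can be taken to lie in one compact set disjoint from $\Sigma\cup|\D_{k+1}|$. Choose a thickening $W_{k+1}\subset\Int W_k$ of $\D_{k+1}$ which misses this set and has collar width less than $1/k$. Put
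$$
V_k=W_k\setminus\Int W_{k+1},\qquad A=\bigcap_{k\geq1}W_k .
$$
Thus the meridians of $\D_k$ are null-homotopic in $V_k$. The set $A$ is compact and invariant, and it contains $\Sigma$. A point of $A\setminus\Sigma$ lies outside the collar part of $W_k$ for large $k$. It then lies in the tubular neighborhood of a disc of $\D_k$, so it has trivial isotropy.

We claim that $W_k\setminus A$ is simply connected for every $k$. By (W2), $W_j$ is obtained from $V_j$ by attaching $2$-handles along meridians of $\D_{j+1}$. By (W1), $W_j$ is simply connected. Therefore $V_j$ is connected, and $\pi_1(V_j)$ is normally generated by these meridians. They are null-homotopic in $V_{j+1}$, so the homomorphism
$$
\pi_1(V_j)\rightarrow\pi_1(V_j\cup V_{j+1})
$$
is trivial. Now $W_k\setminus A$ is the union of the $V_j$, $j\geq k$, glued in a row along the connected manifolds $\partial_+W_{j+1}$. By van Kampen's theorem its fundamental group is generated by the images of the groups $\pi_1(V_j)$. The claim follows.

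Write $\hat N=N\cup_\Sigma\Delta$ with $\Delta$ contractible, and set
$$
Z_k=\Delta\cup W_k,\qquad Z=\bigcap_kZ_k=\Delta\cup A .
$$
The sets $Z_k$ form a basis of neighborhoods of $Z$ in $\hat N$. By (W1), $Z_k$ is homotopy equivalent to a wedge of $2$-spheres, and $H_2(Z_k)=H_2(W_k,\Sigma)$ is generated by the discs of $\D_k$. By Lemma \ref{double}(1), the inclusion $Z_{k+1}\rightarrow Z_k$ is zero on $H_2=\pi_2$, so it is null-homotopic. Moreover, $Z_k\setminus Z=W_k\setminus A$ is simply connected. Hence $Z$ is cellular by (F3), and the quotient map
$$
\kappa:\hat N\rightarrow\hat N/Z=N/A
$$
is homotopic to a homeomorphism $h$.

Since $A$ is invariant, $G$ acts on $N/A$. The action fixes the point $A/A$, and it is smooth on the complement $N\setminus A$, which is an open subset of the interior of $N$. Transport this action to $\hat N$ by $h$, and put $x_\infty=h^{-1}(A/A)$ and $f=h^{-1}\circ\kappa|_N$. All assertions of the theorem follow.
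\qed

\section{Invariant framed links}

Let $G$ be a finite subgroup of $SO(4)$. A framed link $L\subset\s^3$ is {\it admissible} if it is $G$-invariant, the framing integers are constant on orbits of components, and no nontrivial element of $G$ fixes a component pointwise. Equivariant handlebodies built on invariant links are used in \cite{E1,EE}. Here we impose no condition on the framings, as the action on the boundary need not be free.

\begin{lemma}\label{trace}
If $L$ is admissible, the linear action on $B^4$ extends to a smooth action on $N(L)$ which has a complete disc system. The action on $H_2(N(L))$ is given by the action on the oriented components of $L$.
\end{lemma}

\begin{proof}
Let $K$ be a component, with stabilizer $G_K$. Since $G_K$ acts effectively on $K$, we may identify $K$ with $\s^1$ so that $G_K\subset O(2)$. The rotations in $G_K$ act freely on $K$. A reflection acts on the normal plane at each of its two fixed points as a reflection, because it preserves the orientation of $\s^3$. Hence there is a $G_K$-invariant, nowhere zero normal field along $K$: it can be chosen on a fundamental arc and extended by symmetry.

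This field gives a tubular neighborhood $\s^1\times B^2$ on which the rotations and the reflections act by $(z,w)\mapsto(\zeta z,w)$ and $(z,w)\mapsto(\zeta\bar z,\bar w)$ respectively. Any other framing is obtained by using $z^kw$ as the second coordinate, for some $k\in\Z$. In the new coordinates the action is
\begin{equation}\label{handle}
(z,w)\mapsto(\zeta z,\zeta^kw),\qquad (z,w)\mapsto(\zeta\bar z,\zeta^k\bar w).
\end{equation}
These formulas extend over the handle $B^2\times B^2$. We do this for one component in each orbit, translate by $G$, and round the corners equivariantly. The statement on homology follows from $H_2(N(L))=H_2(N(L),B^4)$.

For each of the chosen components, take an interior point $z\in B^2$ with trivial stabilizer in $G_K$. The discs $\{z\}\times B^2$ and their translates form a disc system. Their boundaries are homotopic in $\partial N(L)$ to meridians of the components of $L$, and every component occurs. The manifold $\partial N(L)$ is a Dehn filling of the exterior of $L$, so its fundamental group is normally generated by these meridians.
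\end{proof}

Let $\rho\in SO(4)$ be a {\it half-turn}, that is, an element of order $2$ whose fixed-point set in $\s^3$ is a circle, called the axis. All half-turns are conjugate.

\begin{lemma}\label{meridians}
Let $L$ be admissible for $G=\langle\rho\rangle$. Let $K_1,\dots,K_m$ be invariant components which miss the axis and have even framings. Let $L^+$ be obtained from $L$ by adding a small meridian of each $K_i$, with an arbitrary framing. Then the involution of $N(L)$ extends to a smooth involution of $N(L^+)$ which fixes the $m$ new basis vectors of $H_2$ and has a complete disc system.
\end{lemma}

\begin{proof}
An invariant normal field along $K_i$ gives an invariant parallel copy of $K_i$. The linking number of these two knots is twice that of their images in $\s^3/\rho\cong\s^3$. So the invariant field defines an even framing, and the integer $k$ in \eqref{handle} is even. Thus $\rho$ acts on the handle of $K_i$ by $(z,w)\mapsto(-z,w)$. It fixes the cocore $\{0\}\times B^2$ pointwise.

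The belt circle $\{0\}\times\s^1$ has a neighborhood $B^2\times\s^1$ in $\partial N(L)$ on which $\rho$ acts by the same formula, for any choice of framing. So the involution extends over a $2$-handle attached along this circle with any framing, and it fixes the core of the new handle. The cocore of the handle of $K_i$ is isotopic, through neatly embedded discs, to a meridian disc of $K_i$ pushed into $B^4$. Hence the resulting manifold is $N(L^+)$. The new basis vectors are represented by the fixed spheres formed by the old cocores and the new cores.

Attach the new handles along such thin neighborhoods of the belt circles that they miss the disc system of Lemma \ref{trace}. We have done surgery on cores of the filling solid tori, so $\partial N(L^+)$ is again a Dehn filling of the exterior of $L$. The boundaries of the discs are still homotopic to the meridians of $L$. Hence the system is still complete.
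\end{proof}

Linking numbers can be adjusted equivariantly. Let $K\neq K'$ be components of an admissible oriented link. Take a small meridian of $K'$, with either orientation, and join it to $K$ by a band. By general position, the meridian and the band can be placed in the free part of $\s^3$ so that they are disjoint from their translates. Perform the band sum together with all its translates, and keep the framing integers. We call this a {\it clasp move}. The new link is admissible, and $G$ acts on its oriented components as before. If $e,e'$ are the coordinate functionals of $K,K'$, then the off-diagonal part of the linking matrix changes by
\begin{equation}\label{clasp}
\pm\sum_{g\in G}g\,(e\otimes e'+e'\otimes e).
\end{equation}

\begin{lemma}\label{adapted}
Let $t$ be an isometry of a lattice with $t^2=1$, and let $\{p_i,s_j,y_k,ty_k\}$ be an adapted basis. Then there is an admissible oriented link for $\langle\rho\rangle$ whose linking matrix is the Gram matrix of this basis, and on whose oriented components $\rho$ acts as $t$ does. The components corresponding to the $p_i$ miss the axis.
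\end{lemma}

\begin{proof}
Begin with a split link whose pieces lie in disjoint invariant balls centered on the axis.
\begin{itemize}
\item For each $p_i$, take a round circle about the axis.
\item For each pair $j\neq j'$ with $s_j\cdot s_{j'}$ odd, take a Hopf link both of whose components are reversed by $\rho$. For each remaining $s_j$, take an unknot reversed by $\rho$.
\item For each pair $y_k,ty_k$, take two components interchanged by $\rho$. They form a Hopf link if $y_k\cdot ty_k$ is odd, and an unlink otherwise.
\end{itemize}
Both kinds of Hopf link exist: the two coordinate circles in $\s^3\subset\C^2$ are reversed by complex conjugation, and they are interchanged by $(z_1,z_2)\mapsto(z_2,z_1)$. Use the diagonal of the Gram matrix as the framings.

The difference between the Gram matrix and the linking matrix is a $t$-invariant form. By invariance it vanishes on the pairs $\{p_i,s_j\}$. By construction it is even on the pairs $\{p_i,p_{i'}\}$, $\{s_j,s_{j'}\}$ and $\{y_k,ty_k\}$. For these three kinds of pairs, a clasp move changes the linking number by $\pm2$ and changes no other, by \eqref{clasp}. Any other pair of components is moved by $\rho$ to a different pair. A clasp move then changes its linking number by $\pm1$, and affects only the image pair besides. So the difference can be removed by clasp moves.
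\end{proof}

\section{Theorems 1.1 and 1.2}

In view of Theorem \ref{closing} and (F2), it remains to find invariant links with the correct linking matrix and the correct value of \eqref{ks}. For the Chern manifold a single knot suffices.

\vspace{3mm}

\noindent{\bf Proof of Theorem \ref{chern}}

\vspace{3mm}

Embed $O(2)$ in $SO(4)$ as the group generated by complex conjugation on $\C^2$ and the maps
$$
(z_1,z_2)\mapsto(\zeta^2z_1,\zeta^3z_2),\qquad\zeta\in\s^1 .
$$
The orbit $K$ of $(1/\sqrt2,1/\sqrt2)$ is a trefoil, on which $O(2)$ acts effectively. Give $K$ the framing $+1$, and put $N=N(K)$. Then $\hat N$ is simply connected with intersection form $\langle1\rangle$, and $\ks(\hat N)=\Arf(K)=1$ by \eqref{ks}. Hence $\hat N$ is homeomorphic to $\Ch$. The knot $K$ is admissible for every finite subgroup $G$ of $O(2)$. Lemma \ref{trace} and Theorem \ref{closing} give an effective, almost smooth action of $G$ on $\Ch$.

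Complex conjugation reverses $K$, so it acts by $-1$ on $H_2$. Its fixed-point set in $N$ is a disc in $B^4$ together with one band in the $2$-handle. The boundary of this surface is the fixed-point set in the homology sphere $\partial N$, which is connected by Smith theory. So the surface is a M\"obius band, and the fixed-point set in $\Ch$ is $\R\P^2$.

The element $\zeta=-1$ preserves the orientation of $K$, so it acts trivially on $H_2$. A nearby orbit of $\s^1$ has linking number $6$ with $K$, so we may take $k=\pm5$ in \eqref{handle}. Thus $\zeta=-1$ fixes a disc in $B^4$ and only the center of the $2$-handle. Its fixed-point set in $\Ch$ is the disjoint union of a $2$-sphere and a point.
\qed

\begin{remark}
Take $G=\Z/30\subset\s^1$ in this proof. The two coordinate discs in $B^4$ and the cocore of the handle have generic isotropy groups of orders $2$, $3$ and $5$, and all three reach $\partial N$. So every neighborhood of $x_\infty$ contains five orbit types. An orientation-preserving linear action of a cyclic group on $\R^4$ has at most four. The corresponding question for topological circle actions is discussed in \cite[\S 2]{E2}.
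\end{remark}

\noindent{\bf Proof of Theorem \ref{main}}

\vspace{3mm}

Let $H=H_2(X)$, with the intersection form.

\vspace{2mm}

{\bf Part (1)}. Choose a basis $\mathcal B\sqcup\{a_1,\dots,a_m\}$ as in Lemma \ref{normal}, and realize $\mathcal B$ by a link $L$ as in Lemma \ref{adapted}. Form $L^+$ by adding, for each $i$, a meridian of the component $b_i$ with framing $a_i\cdot a_i$. By Lemma \ref{meridians}, $N=N(L^+)$ has a smooth involution with a complete disc system. By Lemma \ref{normal}(b), there is an isometry $H_2(N)\cong H$ which carries the induced action to $t$. Theorem \ref{closing} gives an almost smooth involution of $\hat N$ with this action on $H_2$. If $\ks(\hat N)=\ks(X)$, we transport it to $X$ by (F2). This is always the case when $H$ is even.

Suppose that $H$ is odd and $\ks(\hat N)\neq\ks(X)$. We shall change $L$ so as to change $\ks$ and keep the linking matrix. Let $L_c$ be the characteristic sublink of $L^+$. It is nonempty because $H$ is odd. It cannot consist of added meridians only. Indeed, if it did and contained $a_i$, then $L_c\cdot b_i$ would be odd, while $b_i\cdot b_i$ is even. So $L_c$ contains a component $K$ of $L$. The characteristic class in $H/2H$ is $t$-invariant, so $L_c$ also contains $\rho K$, which may equal $K$.

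Like every two-bridge link with two components, the Whitehead link can be placed so that a half-turn interchanges its components. Put such a copy $\Omega\cup\rho\Omega$ in a small invariant ball which is centered on the axis and disjoint from $L^+$. Join $K$ to $\Omega$ by a band disjoint from its translate. Perform the band sums along this band and its translate, and keep the framing integers.

The new link is admissible, and $\rho$ acts on its oriented components as before. The components which missed the axis still do. The linking matrix is unchanged, since $\Omega$ and $\rho\Omega$ have linking number zero with each other and with all old components. The new characteristic sublink is obtained by two fusions from the split union of $L_c$ and a Whitehead link. Its Arf invariant is therefore $\Arf(L_c)+1$. By \eqref{ks}, the new link gives the Kirby--Siebenmann invariant of $X$, and the preceding argument applies to it.

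\vspace{2mm}

{\bf Part (2)}. Let $G=\Z/n$. We look for an admissible link $L$ with $\widehat{N(L)}\cong X$ such that $G$ preserves each component with its orientation. Lemma \ref{trace} and Theorem \ref{closing} then give the required action. For such links, \eqref{clasp} shows that a clasp move changes any one linking number by $\pm n$ and leaves the others alone.

Suppose $H$ is even. Let $G$ act on $\C^2$ by scalar multiplication. Each Hopf fiber is invariant, and any two have linking number $1$. By Lemma \ref{congruence}, $H$ has a Gram matrix whose off-diagonal entries are $\equiv1\pmod n$. We realize it by clasp moves on a collection of Hopf fibers, using the diagonal entries as framings. Then $\widehat{N(L)}\cong X$ by (F2).

Suppose $H$ is odd. Let $G$ act by $(z_1,z_2)\mapsto(\zeta z_1,z_2)$, with axis $\{z_1=0\}$. We first note that there are invariant knots missing the axis with either Arf invariant. A round circle about the axis has Arf invariant $0$. If $n$ is odd, its equivariant connected sum with $n$ trefoils has Arf invariant $1$. If $n$ is even, choose $\ell\equiv3\pmod 8$ prime to $n$. The torus knot $\theta\mapsto(e^{i\ell\theta},e^{in\theta})/\sqrt2$ is invariant, and $(n^2-1)(\ell^2-1)/24$ is odd. Each of these knots can be shrunk equivariantly into any invariant ball centered on the axis.

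By Lemma \ref{congruence}, $H$ has a Gram matrix $(Q_{ij})_{1\leq i,j\leq r}$ whose off-diagonal entries are divisible by $2n$. Starting from round circles about the axis and using clasp moves, we find disjoint invariant knots $K_2,\dots,K_r$, missing the axis, with $\lk(K_i,K_j)=Q_{ij}$ for $i\neq j$. Let $J$ be a knot obtained by banding a small unknot to small meridians of the $K_j$, in such a way that
$$
\lk(J,K_j)=Q_{1j}/n,\qquad 2\leq j\leq r .
$$
We choose these circles and bands in the free part of $\s^3$, disjoint from all their translates. Then distinct translates of $J$ have linking number zero. Thus all linking numbers in the link
$$
L^\ast=K_2\cup\dots\cup K_r\cup\bigcup_{g\in G}gJ
$$
are even, and $L^\ast$ is proper.

Let $K_0$ be an invariant knot missing the axis, lying in an invariant ball disjoint from $L^\ast$. Fuse $K_0$ with the $n$ knots $gJ$ along a free orbit of disjoint bands, and call the result $K_1$. Then $L=K_1\cup\dots\cup K_r$, with framings $Q_{ii}$, is an admissible link of the required kind with linking matrix $(Q_{ij})$. As the off-diagonal entries are even, the characteristic sublink is all of $L$, and
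$$
\Arf(L)=\Arf(K_0)+\Arf(L^\ast).
$$
We are free to prescribe $\Arf(K_0)$. By \eqref{ks} we can therefore arrange that $\ks(\widehat{N(L)})=\ks(X)$, and then $\widehat{N(L)}\cong X$ by (F2).
\qed

\begin{thebibliography}{99}

\bibitem{Cas} A. Casson, {\em Three lectures on new infinite constructions in $4$-dimensional manifolds}, in \`A la recherche de la topologie perdue, Progr. Math. {\bf 62}, Birkh\"auser, 1986, 201--244.

\bibitem{CS} J. H. Conway and N. J. A. Sloane, {\em Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.

\bibitem{Dav} R. J. Daverman, {\em Decompositions of Manifolds}, Academic Press, 1986.

\bibitem{E1} A. L. Edmonds, {\em Construction of group actions on four-manifolds}, Trans. Amer. Math. Soc. {\bf 299} (1987), 155--170.

\bibitem{E2} A. L. Edmonds, {\em A survey of group actions on $4$-manifolds}, arXiv:0907.0454.

\bibitem{EE} A. L. Edmonds and J. H. Ewing, {\em Realizing forms and fixed point data in dimension four}, Amer. J. Math. {\bf 114} (1992), 1103--1126.

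\bibitem{FL} B. Farb and E. Looijenga, {\em The Nielsen realization problem for K3 surfaces}, arXiv:2104.08187.

\bibitem{F} M. H. Freedman, {\em The topology of four-dimensional manifolds}, J. Differential Geom. {\bf 17} (1982), 357--453.

\bibitem{FQ} M. H. Freedman and F. Quinn, {\em Topology of $4$-Manifolds}, Princeton Math. Series {\bf 39}, Princeton Univ. Press, 1990.

\bibitem{GGHKP} D. Gabai, D. Gay, D. Hartman, V. Krushkal and M. Powell, {\em Pseudo-isotopies of simply connected $4$-manifolds}, arXiv:2311.11196.

\bibitem{Kir} R. Kirby (ed.), {\em Problems in low-dimensional topology}, in Geometric Topology (Athens, GA, 1993), AMS/IP Stud. Adv. Math. {\bf 2.2}, Amer. Math. Soc., 1997, 35--473.

\bibitem{KM} R. Kirby and P. Melvin, {\em The $3$-manifold invariants of Witten and Reshetikhin--Turaev for $\mathrm{sl}(2,\C)$}, Invent. Math. {\bf 105} (1991), 473--545.

\bibitem{Ko} H. Konno, {\em Dehn twists and the Nielsen realization problem for spin $4$-manifolds}, arXiv:2203.11631.

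\bibitem{Kw} S. Kwasik, {\em On the symmetries of the fake $\C P^2$}, Math. Ann. {\bf 274} (1986), 385--389.

\bibitem{KV} S. Kwasik and P. Vogel, {\em Asymmetric four-dimensional manifolds}, Duke Math. J. {\bf 53} (1986), 759--764.

\bibitem{Mat} T. Matumoto, {\em Homologically trivial smooth involutions on K3 surfaces}, in Aspects of Low-Dimensional Manifolds, Adv. Stud. Pure Math. {\bf 20}, 1992, 365--376.

\bibitem{Per} B. Perron, {\em Pseudo-isotopies et isotopies en dimension quatre dans la cat\'egorie topologique}, Topology {\bf 25} (1986), 381--397.

\bibitem{Q} F. Quinn, {\em Isotopy of $4$-manifolds}, J. Differential Geom. {\bf 24} (1986), 343--372.

\bibitem{Rei} I. Reiner, {\em Integral representations of cyclic groups of prime order}, Proc. Amer. Math. Soc. {\bf 8} (1957), 142--146.

\bibitem{Rep} D. Repov\v{s}, {\em A criterion for cellularity in a topological $4$-manifold}, Proc. Amer. Math. Soc. {\bf 100} (1987), 564--566.

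\bibitem{Rob} R. A. Robertello, {\em An invariant of knot cobordism}, Comm. Pure Appl. Math. {\bf 18} (1965), 543--555.

\bibitem{Ru} D. Ruberman, {\em Involutions on spin $4$-manifolds}, Proc. Amer. Math. Soc. {\bf 123} (1995), 593--596.

\bibitem{W} D. M. Wilczy\'nski, {\em Group actions on the Chern manifold}, Math. Ann. {\bf 281} (1988), 333--340.

\end{thebibliography}

\end{document}
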